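\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\one}{\mathbf{1}}
\numberwithin{equation}{section}

\begin{document}
\title{Condition $(T)$ or Diffusive Behavior for Random Walks\\ with a Random Drift along One Axis in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider random walks in a uniformly elliptic i.i.d.\ environment on $\Z^d$, $d\ge3$, whose transition probabilities are random along one axis and constant in the other directions. We show that such a walk is transient, and that it either satisfies condition $(T)$ or obeys a quenched invariance principle with no centering and non-degenerate covariance. No smallness and no symmetry of the disorder are assumed, and no invariant measure for the environment is used. The main case is $d=3$, where the transverse motion is recurrent. It includes the three-dimensional version of an example of Kalikow, which had been understood for weak disorder. The key step is a concentration estimate, obtained from duality, that beats the critical bound by a power of the logarithm.
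\end{abstract}

\section{Introduction}

Condition $(T)$ was introduced by Sznitman \cite{szn01} for random walks in random environment. Schmitz \cite{schmitz} checked it for several classes of diffusions, and proposed it as the property that separates ballistic from non-ballistic behavior when $d\ge2$. For walks in i.i.d.\ environments the ballistic side is now well developed. Condition $(T)$ follows from polynomial estimates, see \cite{BDR}, \cite{GR}. The recent preprints \cite{oai1}, \cite{oai2} prove the directional zero-one law, and show that directional transience implies ballisticity.

Much less is known on the other side. When $d\ge3$, one expects a walk for which $(T)$ fails to be transient and diffusive, but even transience is open in general. Diffusive behavior has been proved in three situations. In the first, an invariant measure for the environment viewed from the particle is at hand, as for balanced walks \cite{lawler} or doubly stochastic walks \cite{KT}. In the second, the disorder is weak and its law is symmetric, see Bricmont and Kupiainen \cite{BK}, Sznitman and Zeitouni \cite{SZ}, Baur and Bolthausen \cite{BB}, and Baur \cite{baur}. In the third, due to Bolthausen, Sznitman and Zeitouni \cite{BSZ}, the disorder is arbitrary, but some coordinates perform a simple random walk. Their method uses cut times. It needs five such coordinates for the law of large numbers, and seven, together with a symmetry, for the quenched invariance principle.

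This article proves the expected dichotomy, at arbitrary disorder, for a class of walks that includes dimension three. The setting is as follows. Let $d\ge3$, and write $x=(z,y)\in\Z\times\Z^{d-1}$. Fix $\gamma,\kappa>0$. Under $\mP$, the transition probabilities $\om(x,\cdot)$, $x\in\Z^d$, of a nearest neighbor walk are i.i.d.\ and satisfy
\begin{equation}\label{eq:model}
\om(x,\pm e_i)=\gamma\quad(2\le i\le d),\qquad \om^\pm(x):=\om(x,\pm e_1)\ge\kappa .
\end{equation}
Thus $\om^++\om^-$ is constant, and the law of $\om^+(0)$ is otherwise arbitrary. We write $P_{x,\om}$ for the quenched law of the walk $X$ started at $x$, and $P=\mP\times P_{0,\om}$ for the annealed law. The expectations are $E_{x,\om}$ and $E$. For $\ell\in S^{d-1}$ and $b,L>0$, let $T_{\ell,b,L}$ be the exit time from the slab $\{x:-bL<x\cdot\ell<L\}$.

\begin{defn}
Condition $(T)|\ell$ holds if, for all $\ell'$ in a neighborhood of $\ell$ and all $b>0$,
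\[
\limsup_{L\to\infty}L^{-1}\log P[X_{T_{\ell',b,L}}\cdot\ell'<0]<0 .
\]
\end{defn}

\begin{thm}\label{thm:main}
$(d\ge3)$ Assume (\ref{eq:model}). The walk is transient in $\mP$-almost every environment, and exactly one of the following holds.
\begin{itemize}
\item[i)] Condition $(T)|e_1$ or $(T)|{-e_1}$ holds, and $X_n/n\to ve_1$, $P$-a.s., with $v\ne0$ deterministic.
\item[ii)] There is $D\in(0,\infty)$ such that for $\mP$-a.e.\ $\om$, under $P_{0,\om}$, the process $n^{-1/2}X_{\lfloor n\cdot\rfloor}$ converges in law to a Brownian motion with covariance matrix $\mathrm{diag}(D,2\gamma,\dots,2\gamma)$.
\end{itemize}
If $\om^+(0)$ and $\om^-(0)$ have the same law, then ii) holds.
\end{thm}

In this class, therefore, $(T)$ characterises ballistic behavior, and no anomalous regime lies between ballistic and diffusive behavior. A special case is the following.

\begin{cor}\label{cor:kalikow}
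Let $d=3$, $\gamma=1/6$, and $\om^+(x)=1/6\pm\varepsilon$ with i.i.d.\ fair signs. For every $\varepsilon\in(0,1/6)$, the walk is transient and satisfies the quenched invariance principle.
\end{cor}

This is the three-dimensional form of Problem 4 in Kalikow \cite{kalikow}. For small $\varepsilon$, transience was obtained in \cite{BB} and the invariance principle in \cite{baur}. Our method does not reach the planar form of that problem, and it relies on the special structure (\ref{eq:model}).

We now describe the proof. Resampling the environment site by site bounds the variance of a quenched probability by the supremum of the Green function. Estimates of this type are familiar in homogenization, see Gloria and Otto \cite{GO}. When $d=3$, the transverse walk only bounds this Green function by a constant, which gives no concentration.

In Section 2 we combine the usual energy inequality with a second one, which comes from Siegmund's duality \cite{siegmund}. This replaces the local time $\ell$ of the transverse walk at a point by $\ell^{2/3}$. Up to time $t$, a planar walk visits a typical point with probability of order $1/\log t$, and then about $\log t$ times. So $E[\ell]$ is of order one, whereas $E[\ell^{2/3}]$ is of order $(\log t)^{-1/3}$.

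In Section 3 we show that the displacement along the axis has a single scale, up to logarithms, and that this scale grows at least polynomially. The use of monotonicity and of Harris' inequality there is borrowed from work on walks in dynamic environments, see \cite{BHT}, \cite{BHO}.

In Section 4 we apply the logarithmic gain on many disjoint annuli, and obtain a bound on the quenched Green function that holds with very high probability. Section 5 feeds this bound back into the resampling estimate and concludes.

\medskip\noindent{\bf Convention on constants:} Positive constants $c,C$ may depend on $d$ and on the law of $\om(0,\cdot)$, and may change from line to line. The parameter $t$ is always large, and $\La=\log t$. A quantity is \emph{negligible} if it is $O(\exp(-\La^{1+c}))$ for some $c>0$. A property of $\om$ holds \emph{with overwhelming probability} (w.o.p.) if it fails with negligible $\mP$-probability. Suppose that an event for the increments of the walk has negligible annealed probability. By Markov's inequality and a union bound, w.o.p.\ its quenched probability is then negligible simultaneously for all starting points $|x|\le t^C$. We use this without further comment.

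\section{A concentration estimate}

\subsection{The monotone flow}

From now on the walk jumps at the times of a Poisson process of rate one. This affects none of the claims of Theorem \ref{thm:main}. Write $X_s=(Z_s,Y_s)$. Then $Y$ is a simple random walk independent of $\om$, and we denote its transition kernel by $q_s(\cdot)$. The standard facts on $Y$ that we need are listed in the Appendix.

Given $\om$ and $Y$, the process $Z$ is a birth and death chain with rates $\om^\pm(z,Y_s)$. We construct it from all starting points at once. Attach to each level $z$ two independent Poisson processes of unit intensity on $\mathbb R_+\times[0,1]$, labelled $+$ and $-$. A point $(s,U)$ with label $\pm$ moves all particles at level $z$ to $z\pm1$ if $U\le\om^\pm(z,Y_s)$. Let $\Phi_{s,u}(z)$ be the position at time $u$ of the particle that is at $z$ at time $s$.

The variable $\Phi_{s,u}(z)$ is non-decreasing in $z$ and in each $\om^+(x)$. Given $(\om,Y)$, the maps attached to disjoint time intervals are independent. Given $Y$ alone, the law of $\Phi_{s,u}(z)-z$ does not depend on $z$. It depends on $Y$ only through its increments on $[s,u]$, and is unchanged when $Y$ is replaced by $-Y$. Harris' inequality for the product measure $\mP$ gives, for disjoint time intervals $(s_i,u_i)$,
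\begin{equation}\label{eq:harris}
P\Big[\bigcap_i\{\Phi_{s_i,u_i}(z_i)\ge z_i'\}\,\Big|\,Y\Big]\ge\prod_iP[\Phi_{s_i,u_i}(z_i)\ge z_i'\,|\,Y].
\end{equation}
The factors on the right-hand side are independent. The same holds with $\le$ in all the events.

\subsection{Two energy inequalities}

Fix $\om$, a path $Y$ on $[0,u]$, and levels $z_0,z_1$. Averaging over the Poisson processes only, let
\begin{equation}\label{eq:pa}
\begin{aligned}
p_s(z)&=\mathrm{Prob}[\Phi_{0,s}(z_0)=z],\qquad h_s(z)=\mathrm{Prob}[\Phi_{s,u}(z)>z_1],\\
a_s(z)&=h_s(z+1)-h_s(z).
\end{aligned}
\end{equation}
Observe that $a_s\ge0$ and $\sum_za_s(z)=1$.

\begin{lemma}\label{lem:energy}
Uniformly in $\om,Y,u,z_0,z_1$,
\[
\int_0^u\sum_z\big[p_s(z)\,(a_s(z)+a_s(z-1))\big]^{3/2}\,ds\le C .
\]
\end{lemma}

\begin{proof}
Write $w^\pm(z)=\om^\pm(z,Y_s)$, and omit the index $s$. The martingale $h_s(Z_s)$ takes values in $[0,1]$. Computing its bracket gives
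\begin{equation}\label{eq:en1}
\int_0^u\sum_za(z)^2\,\big(w^+(z)p(z)+w^-(z+1)p(z+1)\big)\,ds\le1 .
\end{equation}
Let $k(z)=\sum_{z'\le z}p(z')$, and introduce the dual generator
\[
L^*f(z)=w^-(z+1)\,(f(z+1)-f(z))+w^+(z)\,(f(z-1)-f(z)).
\]
The forward equation for $p$ reads $\partial_sk=L^*k$. The backward equation for $h$ gives
\[
-\partial_sa(z)=w^-(z)a(z-1)+w^+(z+1)a(z+1)-(w^-(z+1)+w^+(z))\,a(z),
\]
which is the transpose of $L^*$ applied to $a$. Hence
\[
\partial_s\sum_zak^2=\sum_za\,\big(2kL^*k-L^*(k^2)\big)
=-\sum_za(z)\big(w^+(z)p(z)^2+w^-(z+1)p(z+1)^2\big).
\]
Since $0\le\sum_z ak^2\le1$, we obtain
\begin{equation}\label{eq:en2}
\int_0^u\sum_za(z)\,\big(w^+(z)p(z)^2+w^-(z+1)p(z+1)^2\big)\,ds\le1 .
\end{equation}
The claim follows from (\ref{eq:en1}), (\ref{eq:en2}), $w^\pm\ge\kappa$, and $2(pa)^{3/2}\le pa^2+p^2a$.
\end{proof}

\subsection{Resampling one site}

Let $T$ be an independent exponential time with mean $t$, let $O\subset\Z^{d-1}$, and let $\alpha$ be a probability on $\Z^{d-1}$. We kill the walk at time $T$, or earlier if $Y$ leaves $O$. For bounded $f$ and $z_0\in\Z$, set
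\begin{equation}\label{eq:F}
h(x)=E_{x,\om}[f(X_T);\,Y_{[0,T]}\subset O],\qquad F(\om)=\sum_y\alpha(y)\,h(z_0,y).
\end{equation}
Let $G(x)$ be the expected time spent at $x$ before killing, when $Z_0=z_0$ and $Y_0$ has law $\alpha$. Define
\[
V(\om)=\sum_x\sup_{\om'}\,(F(\om')-F(\om))^2,
\]
where the supremum is over the environments that satisfy (\ref{eq:model}) and agree with $\om$ off $x$. By (\ref{eq:BBLM}), bounds on $V$ give concentration of $F$. Let $\ell_y$ be the time spent by $Y$ at $y$ before $T$.

\begin{prop}\label{prop:V}
For every $\om$:
\begin{itemize}
\item[i)] $V\le C\,\|f\|_\infty^2\,\sup_xG(x)$.
\item[ii)] If $f(z,y)=g(y)\one_{\{z>z_1\}}$ or $f(z,y)=g(y)\one_{\{z\le z_1\}}$, with $g\ge0$, then
\[
V\le C\,\sup_yE_\alpha\big[g(Y_T)\,\ell_y^{2/3}\big],
\]
where $E_\alpha$ is the expectation for the walk $Y$ started from $\alpha$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\om'$ agree with $\om$ off $x$, and let $G'$ be the corresponding Green function. The resolvent identity gives
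\[
|F(\om')-F(\om)|\le G'(x)\,|h(x+e_1)-h(x-e_1)| .
\]
If the column of $x$ lies in $O$, then $G(x)$ is the probability of reaching $x$ before killing, divided by $1/t+\sum_e\om(x,e)\,r_e$. Here $r_e$ is the probability that the walk from $x+e$ is killed before it reaches $x$. Neither of these probabilities depends on $\om(x,\cdot)$, so $G'(x)\le G(x)/\kappa$. Therefore
\begin{equation}\label{eq:V}
V\le C\sum_xG(x)^2\,|\nabla h|(x)^2,\qquad|\nabla h|(x):=\sum_\pm|h(x\pm e_1)-h(x)| .
\end{equation}
The bracket of the martingale closed by $f(X_T)\one_{\{Y_{[0,T]}\subset O\}}$ shows that $\sum_xG|\nabla h|^2\le C\|f\|_\infty^2$. This proves i).

The two choices of $f$ in ii) give the same $|\nabla h|$, so we take the first. Put $\Psi=g(Y_T)\one_{\{Y_{[0,T]}\subset O\}}$. Define $p,a$ by (\ref{eq:pa}) with $u=T$, and for $x=(z,y)$ let
\[
j_s(z)=p_s(z)(a_s(z)+a_s(z-1)),\qquad e(x)=\int_0^T\one_{\{Y_s=y\}}\,j_s(z)^{3/2}\,ds .
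\]
Lemma \ref{lem:energy} says that $\sum_xe(x)\le C$, for every $Y$ and $T$. We use the Markov property of $Y$, the lack of memory of $T$, and then H\"older's inequality:
\[
G(x)|\nabla h|(x)=E_\alpha\Big[\Psi\int_0^T\one_{\{Y_s=y\}}\,j_s(z)\,ds\Big]\le E_\alpha\big[\Psi\,\ell_y^{1/3}e(x)^{2/3}\big].
\]
By the Cauchy--Schwarz inequality and $e(x)\le C$, the square of the right-hand side is at most $C\,E_\alpha[\Psi\ell_y^{2/3}]\,E_\alpha[\Psi e(x)]$. Summing over $x$ in (\ref{eq:V}), we find
\begin{equation}\label{eq:Vgen}
V\le C\,E_\alpha[g(Y_T)]\,\sup_yE_\alpha\big[g(Y_T)\ell_y^{2/3}\big].
\end{equation}
This is ii), with a constant that is proportional to $E_\alpha[g(Y_T)]$. We will use it in the explicit form (\ref{eq:Vgen}).
\end{proof}

\section{The scale of the axial displacement}

In this section $T$ is exponential with mean $t$. For a small $\delta>0$, to be fixed in Lemma \ref{lem:center}, let $\sigma(t)$ be the largest integer $\sigma\ge0$ such that
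\begin{equation}\label{eq:sigma}
P[\,|Z_T-m(Y_T)|\ge\sigma]\ge\delta\qquad\text{for every function }m:\Z^{d-1}\to\mathbb R .
\end{equation}
So $\sigma(t)$ measures the spread of $Z_T$ given $Y_T$. The main result of the section is that $\sigma(t)$ also controls the tails.

\begin{prop}\label{prop:scale}
There are $\beta\in(0,1)$ and $\rho>1$ such that for large $t$:
\begin{itemize}
\item[i)] $\sigma(t)\ge t^\beta$, and $\sigma(t')\ge(t'/t)^\beta\,\sigma(t)$ for all $t'\ge\rho t$;
\item[ii)] $P[\,\sup_{s\le t\La^2}|Z_s|\ge\La^{16}\sigma(t)]$ is negligible.
\end{itemize}
\end{prop}

We need two lemmas. Write $b=b(t)=8(\sigma(t)+1)$.

\begin{lemma}\label{lem:center}
If $\delta$ is small enough, then $P[\,|Z_T|\ge b]\le10^{-6}$ for large $t$.
\end{lemma}

\begin{proof}
Here $o(1)$ denotes a quantity that tends to $0$ when $t\to\infty$ and then $\delta\to0$. Let $m(y)$ be a median of $Z_T$ given $Y_T=y$. By the symmetry $Y\to-Y$ we may take $m$ even. Put $W=2(\sigma(t)+1)$. The maximality of $\sigma(t)$ gives
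\begin{equation}\label{eq:med}
P[\,|Z_T-m(Y_T)|\ge W]\le3\delta .
\end{equation}
Run the walk for two consecutive independent copies $T',T''$ of $T$, and let $Y',Y''$ be the two increments of $Y$. The law of $T'+T''$ has density $s/t$ with respect to that of $T$. So (\ref{eq:med}) implies
\[
P[\,|Z_{T'+T''}-m(Y'+Y'')|\ge W]=o(1).
\]
On the other hand, (\ref{eq:harris}) and (\ref{eq:med}) show the following, outside a set of values of $(Y',Y'')$ of probability $o(1)$. Each of the events
\[
Z_{T'+T''}>m(Y')+m(Y'')-2W,\qquad Z_{T'+T''}<m(Y')+m(Y'')+2W
\]
has conditional probability $1-o(1)$. Hence, with probability $1-o(1)$,
\begin{equation}\label{eq:add}
|m(Y'+Y'')-m(Y')-m(Y'')|\le3W .
\end{equation}
Let $\mu$ be the law of $Y_T$. The pair $(Y'+Y'',-Y'')$ has density $\mu(y_1+y_2)/\mu(y_1)$ with respect to $\mu\otimes\mu$. By (\ref{eq:srw2}), this density is bounded uniformly in $t$, except on an event of arbitrarily small probability for the pair. So (\ref{eq:add}) applies to this pair as well. As $m$ is even, we get
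\[
|m(Y')-m(Y'+Y'')-m(Y'')|\le3W
\]
with probability $1-o(1)$. Adding this to (\ref{eq:add}) gives $|m(Y'')|\le3W$ with probability $1-o(1)$. Since $b=4W$, the claim follows from (\ref{eq:med}).
\end{proof}

We now fix $\delta$. The next lemma says that a large displacement in a short time must be rare, because otherwise it would occur before time $t$ and persist.

\begin{lemma}\label{lem:rare}
For large $t$, $1\le\tau\le t/2$ and $n=\lfloor t/\tau\rfloor$,
\[
P[\,|Z_\tau|\ge3b(t)]\le C\,(\log n)^3/n .
\]
\end{lemma}

\begin{proof}
We bound $\theta=P[Z_\tau\ge3b]$. The other tail is treated in the same way. We may assume $\theta\ge1/n$.

Let $\mathcal N$ be the set of $u\in[0,4t]$ with $P[\,|Z_u|\ge b]>1/10$. By Lemma \ref{lem:center}, its Lebesgue measure is at most $t/1000$. Put $u_i=u_0+i\tau$. By averaging over $u_0\in[0,\tau]$ and $u_*\in[3t,4t]$, we can choose these two times so that $u_*\notin\mathcal N$, and so that $u_i\notin\mathcal N$ and $u_*-u_{i+1}\notin\mathcal N$ for at least $9n/10$ indices $0\le i<n$. Define
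\[
A_i=\{\Phi_{u_i,u_{i+1}}(-b)\ge2b\},\qquad B_i=\{Z_{u_i}\ge-b\}\cap A_i\cap\{\Phi_{u_{i+1},u_*}(2b)\ge b\},
\]
and $N=\sum_{i<n}\one_{A_i}$, so that $E[N]=n\theta$. By (\ref{eq:harris}), $P[B_i]\ge0.81\,\theta$ for the indices just chosen. By monotonicity, $Z_{u_*}\ge b$ on $B_i$. Therefore
\begin{equation}\label{eq:second}
0.7\,n\theta\le\sum_iP[B_i]\le E[N;Z_{u_*}\ge b]\le0.1\,n\theta+\sqrt{\mathrm{Var}\,N}.
\end{equation}

Given $Y$, the events $A_i$ and $A_j$ are independent unless the $i$-th and $j$-th pieces of $Y$ intersect. Moreover, the variables $P[A_i|Y]$ are independent. So for $i<j$, the covariance of $A_i$ and $A_j$ is at most the probability that $A_i$ occurs and the two pieces intersect. Let $r_i$ be the diameter of the $i$-th piece. For $j\ge i+2$, given that piece, (\ref{eq:srw1}) bounds the probability of an intersection by $C(1+r_i^2/\tau)/(j-i-1)$. The variable $r_i/\sqrt\tau$ has an exponential tail, uniformly in $\tau\ge1$, so $E[r_i^2/\tau;A_i]\le C\theta\log^2(e/\theta)$. It follows that $\mathrm{Var}\,N\le Cn\theta(\log n)^3$. Inserting this in (\ref{eq:second}) proves the claim.
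\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scale}]
i) By ellipticity, $P[Z_1\ge k]>0$ for every $k$. Lemma \ref{lem:rare} with $\tau=1$ thus shows that $\sigma(t)\to\infty$.

Next, (\ref{eq:sigma}) with $m=0$ provides a time $u\le Ct$ and a sign such that $P[\pm Z_u\ge\sigma(t)]\ge\delta/4$. Necessarily $u\ge\delta/4$. Fix an integer $k\ge100+4/\delta$. By (\ref{eq:harris}),
\[
P[\,|Z_{ku}|\ge k\sigma(t)]\ge(\delta/4)^k .
\]
If $\rho$ is large and $t'\ge\rho t$, Lemma \ref{lem:rare} with $t'$ in place of $t$ and $\tau=ku$ forces $k\sigma(t)<3b(t')$. Hence $\sigma(t')\ge2\sigma(t)$. Iterating this inequality gives i).

ii) Let $a=3b(t)$ and $\tau=t/\La^7$. Consider the dyadic subintervals $I$ of $[0,\tau]$ of length at least one. They form at most $2\La$ generations. By Lemma \ref{lem:rare}, a particle at a given level moves by $a$ or more across $I$ with probability at most $C\La^3|I|/t$. Sum this bound over all $I$, and over the levels $z\in a\Z$ with $|z|\le\La^2a$. The result is at most $C\La^6\tau/t=o(1)$.

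Outside this event, by monotonicity, every particle in $[-(\La^2-1)a,(\La^2-1)a]$ moves by at most $2a$ across each $I$. An endpoint of a shortest dyadic interval is reached from $0$ through at most one interval of each generation. So $|Z|\le4\La a$ at all these times. With probability $1-o(1)$, the walk makes at most $\La$ jumps between any two consecutive ones. Thus, with $w=\lceil5\La a\rceil+1$,
\[
P[\,\sup_{s\le\tau}|Z_s|\ge w]=o(1).
\]
Let $\mathcal Y$ be the set of paths $Y$ for which the conditional probability of this event is at most $1/2$. Then $P[\mathcal Y]=1-o(1)$.

Fix $Y\in\mathcal Y$, and start particles at time $0$ at the levels $(2j-1)w$, $1\le j\le k$. If $Z$ reaches $2kw$ by time $\tau$, then by monotonicity the $j$-th particle leaves the interval $((2j-2)w,2jw)$, for every $j$. Given $Y$, these $k$ events involve disjoint sets of levels, and so are independent. Hence
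\[
P[\,\sup_{s\le\tau}|Z_s|\ge2kw\,|\,Y]\le2\cdot2^{-k},\qquad Y\in\mathcal Y .
\]
Take $k=\lceil\La^2\rceil$. Then w.o.p., for all $|x|\le t^2$, the $P_{x,\om}$-probability that $Z$ moves by $2kw$ within time $\tau$ is at most $P[\mathcal Y^c]+o(1)\le1/2$. By the strong Markov property, w.o.p.\ a displacement of $2k^2w$ within time $\tau$ has negligible probability, for all $|x|\le t^2/2$. The interval $[0,t\La^2]$ is covered by $\lceil\La^9\rceil$ intervals of length $\tau$, and $2k^2w\lceil\La^9\rceil<\La^{16}\sigma(t)$. This proves ii).
\end{proof}

\section{An upper bound on the Green function}

\begin{prop}\label{prop:green}
With overwhelming probability, for all $x_0\in\Z^d$ and $t'\ge t$,
\begin{equation}\label{eq:green}
\int_t^\infty e^{-s/t'}\,P_{x_0,\om}[X_s=0]\,ds\le e^{-\sqrt\La}\,\log t' .
\end{equation}
\end{prop}

When $d\ge4$, this follows from $q_s\le Cs^{-3/2}$. For the rest of the section we assume $d=3$.

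\subsection{The stages}

Let $B_1=20/\beta$. The constant $B_2\ge B_1+5$ will be fixed below. For $j\ge0$ put
\[
t_j=t^{1/2}\La^{jB_2},\qquad\tau_j=t_j/\La^{B_1},\qquad r_j=\La^2\sqrt{t_j},\qquad w_j=\lfloor\sigma(t_j)/10\rfloor .
\]
Let $n$ be the largest $j$ with $t_j\le t^{3/4}$, so that $n\ge c\La/\log\La$. For $1\le j\le n$, \emph{stage} $j$ consists of three steps, of durations $\tau_j$, $T_j$ and $\tau_j$. The $T_j$ are independent exponential times with means $t_j$. Let $S_j=\sum_{i=1}^j(2\tau_i+T_i)$ and
\[
M_j=\sum_y\,\sup_z\,P_{(z,y),\om}[X_{S_j}=0].
\]
Here stage $j$ is run first and stage $1$ last. We have $M_0=1$. Since the kernel of $Y$ is doubly stochastic, $M_j\le M_{j-1}$.

By Proposition \ref{prop:scale}, $\La^{16}\sigma(\tau_j)\le w_j$. Hence w.o.p., for all $j\le n$ and $|x|\le t^2$,
\begin{equation}\label{eq:short}
P_{x,\om}\big[\sup_{s\le2\tau_j}|Z_s-Z_0|\ge w_j\big]\quad\text{is negligible.}
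\end{equation}
We also introduce the disjoint annuli $O_j=\{y\in\Z^2:r_{j-1}<|y|\le r_j\}$.

\begin{lemma}\label{lem:stage}
For $1\le j\le n$ there is an event $\mathcal G_j$, determined by the environment in $\Z\times O_j$, such that $\mP[\mathcal G_j^c]\le C\exp(-\La^{1/4})$ and, when $\mathcal G_j$ and (\ref{eq:short}) hold,
\begin{equation}\label{eq:contract}
M_j\le(1-\delta^2/200)\,M_{j-1}+\text{a negligible term.}
\end{equation}
\end{lemma}

\begin{proof}
We write $\tau,T,w,\sigma$ for $\tau_j,T_j,w_j,\sigma(t_j)$. The proof has four steps.

\emph{Step 1: the later stages.} Let $H(y)=\sup_zP_{(z,y),\om}[X_{S_{j-1}}=0]$, whose sum is $M_{j-1}$. Let $\varphi(x)=P_{x,\om}[X_{\tau+S_{j-1}}=0]$, so that $\varphi(z,y)\le(q_\tau*H)(y)$.

Up to a negligible probability, $S_{j-1}\le\La^2t_{j-1}\le\tau$. So $H$ has negligible mass outside $\{|y|\le r_{j-1}\}$. Since $r_{j-1}=o(\sqrt\tau)$, (\ref{eq:srw1}) shows that $q_\tau*H$ differs from $M_{j-1}q_\tau$, in $\ell^1$, by $o(M_{j-1})$ plus a negligible term. Furthermore, $\sum_y\sup_{|z|>w}\varphi(z,y)$ is negligible. This follows from (\ref{eq:short}) and monotonicity for $|y|\le t$, and from the tail of $Y$ for $|y|>t$. Applying the Markov property at time $\tau+T$, we obtain
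\begin{equation}\label{eq:step1}
M_j\le M_{j-1}\Big(o(1)+\sum_y\sup_zE_{(z,y),\om}\big[q_\tau(Y_{\tau+T});\,|Z_{\tau+T}|\le w\big]\Big)+\text{negligible}.
\end{equation}
Without the constraint on $Z$, the expectation equals $\pi(y):=P[Y_T+\xi=-y]$, where $\xi$ is independent with law $q_{2\tau}$. As $\sum_y\pi(y)=1$, we must show that the constraint removes a fixed fraction of $\pi(y)$, for a fixed fraction of the points $y$.

\emph{Step 2: annealed spread.} Consider the law of $Z_T$ under $P$, given $Y_T+\xi=-y$. Let $l(y)\le u(y)$ be its quantiles of order $\delta/4$ and $1-\delta/4$, and let $m=(l+u)/2$. For each value of $\xi$, (\ref{eq:sigma}) applies to the function $m(-\cdot-\,\xi)$. Therefore
\[
\delta\le P[\,|Z_T-m(-Y_T-\xi)|\ge\sigma]\le\delta/2+\pi[u-l\ge2\sigma].
\]
So on a set of points $y$ of $\pi$-measure at least $\delta/2$, both $Z_T\ge m(y)+\sigma$ and $Z_T\le m(y)-\sigma$ have conditional probability at least $\delta/4$.

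Put $z^*=z^*(y)=\lfloor-m(y)\rfloor$ and
\[
F^\pm(y)=\sum_{y'}q_\tau(y'-y)\,E_{(z^*\mp w,\,y'),\om}\big[q_\tau(Y_T);\ \pm Z_T>w,\ Y_{[0,T]}\subset O_j\big].
\]
If the constraint $Y_{[0,T]}\subset O_j$ were dropped, then $\mE[F^\pm(y)]\ge\delta\pi(y)/4$ on the set just found, because $2w+1<\sigma$. By reversibility of $Y$, the total loss caused by the constraint, summed over $y$, is at most the probability that $Y$ started from $q_\tau$ leaves $O_j$ before $T$. By (\ref{eq:srw1}) and (\ref{eq:srw3}), this probability is at most
\[
o(1)+C\,\frac{\log(t_j/\tau)}{\log(t_j/r_{j-1}^2)}=o(1)+\frac{CB_1}{B_2-4}.
\]
We fix $B_2$ so that it is at most $\delta^2/64$. The points $y$ where the loss exceeds $\delta\pi(y)/8$ then have $\pi$-measure at most $\delta/8$. We discard them. We also discard those with $|y|>C\sqrt{t_j}$ or $|m(y)|>t$, which have $\pi$-measure at most $\delta/8$ if $C$ is large. There remains a deterministic set $\Gamma$ with
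\begin{equation}\label{eq:Gamma}
\pi[\Gamma]\ge\delta/4,\qquad\mE[F^\pm(y)]\ge\delta\pi(y)/8\ge c/t_j\quad\text{for }y\in\Gamma .
\end{equation}

\emph{Step 3: concentration.} We apply (\ref{eq:Vgen}) to $t_jF^\pm(y)$, with $\alpha=q_\tau(\cdot-y)$ and $g=t_jq_\tau$. Let $g_0=\int_0^\infty e^{-s/t_j}q_s\,ds$. Then $g_0(0)\ge c\La$ and $\sup(q_\tau*g_0)\le K:=C\log\La$, see (\ref{eq:srw3}). From any starting point, the expectation of $g(Y_T)$ is a value of $q_\tau*g_0$, and so is at most $K$. The Markov property gives, for every $y'$,
\[
E_\alpha[g(Y_T)\,\ell_{y'}]\le K^2,\qquad E_\alpha[g(Y_T);\ell_{y'}>0]\le\frac{K}{g_0(0)}\,K\le\frac{CK^2}{\La}.
\]
By H\"older's inequality, $E_\alpha[g(Y_T)\ell_{y'}^{2/3}]\le CK^2\La^{-1/3}$. Thus $V\le CK^3\La^{-1/3}$ in every environment. By (\ref{eq:BBLM}) and (\ref{eq:Gamma}),
\[
\mP[F^\pm(y)<\delta\pi(y)/16]\le\exp(-\La^{1/4}),\qquad y\in\Gamma .
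\]
Let $\mathcal G_j$ be the event that the points $y\in\Gamma$ with $\min_\pm F^\pm(y)\ge\delta\pi(y)/16$ have $\pi$-measure at least $\delta/8$. It is determined by the environment in $\Z\times O_j$. Markov's inequality gives the stated bound on $\mP[\mathcal G_j^c]$.

\emph{Step 4: conclusion.} Let $y\in\Gamma$ and $z\ge z^*(y)$. By monotonicity and (\ref{eq:short}), the walk from $(z,y)$ satisfies $Z_\tau\ge z^*-w$, up to a negligible probability. By monotonicity again,
\[
E_{(z,y),\om}[q_\tau(Y_{\tau+T});\,Z_{\tau+T}>w]\ge F^+(y)-\text{negligible}.
\]
If $z\le z^*(y)$, the same holds with $Z_{\tau+T}<-w$ and $F^-(y)$. In both cases the expectation in (\ref{eq:step1}) is at most $\pi(y)-\min_\pm F^\pm(y)$, plus a negligible term. On $\mathcal G_j$, the sum in (\ref{eq:step1}) is therefore at most $1-\delta^2/128+o(1)$. This gives (\ref{eq:contract}).
\end{proof}

\subsection{The proof of Proposition \ref{prop:green}}

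The events $\mathcal G_j$ are independent. The probability that at least half of them fail is at most
\[
2^n\big(C\exp(-\La^{1/4})\big)^{n/2}\le\exp(-c\La^{5/4}/\log\La),
\]
which is negligible. By Lemma \ref{lem:stage}, w.o.p.\ $M_n\le\exp(-c\La/\log\La)$.

Since $S_n\le t$ with probability at least $1/2$, the left-hand side of (\ref{eq:green}) is at most
\[
2\int_0^\infty e^{-s/t'}P_{x_0,\om}[X_{s+S_n}=0]\,ds\le2M_n\int_0^\infty e^{-s/t'}\sup_yq_s(y)\,ds\le CM_n\log t' .
\]
The first inequality is the Markov property at time $s$. The proposition follows. \hfill$\Box$

\section{The proof of Theorem \ref{thm:main}}

\subsection{Transience}

Take $x_0=0$ and $t'=t^2$ in (\ref{eq:green}). W.o.p., the expected time spent at $0$ during $[t,t^2]$ is at most $C\La e^{-\sqrt\La}$. Along $t=2^{2^k}$, these bounds and the exceptional probabilities are both summable. By the Borel--Cantelli lemma, $\int_0^\infty P_{0,\om}[X_s=0]\,ds<\infty$ for $\mP$-a.e.\ $\om$.

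\subsection{Concentration of the quenched moments}

Let $T$ be exponential with mean $t$, and put
\[
\mathfrak m(t)=E[Z_T],\qquad Q(t)=E[Z_T^2].
\]
By (\ref{eq:sigma}), $Q(t)\ge\delta\sigma(t)^2$.

\begin{prop}\label{prop:moments}
Fix $A>0$, and write $\zeta=X_T-X_0$. W.o.p., for all $|x|\le t^A$ and $2\le i\le d$,
\[
\frac{|E_{x,\om}[\zeta_1]-\mathfrak m(t)|}{\sqrt{Q(t)}}+\frac{|E_{x,\om}[\zeta_1^2]-Q(t)|}{Q(t)}+\frac{|E_{x,\om}[\zeta_1\zeta_i]|}{\sqrt{tQ(t)}}\le\La^{-A}.
\]
\end{prop}

\begin{proof}
By a union bound we may take $x=0$. Note that $E[\zeta_1\zeta_i]=0$, by the symmetry $Y\to-Y$. Put $W=\La^{16}\sigma(t)$. Truncate $\zeta_1$ at $\pm W$ and $\zeta_i$ at $\pm\La^2\sqrt t$. By Proposition \ref{prop:scale} and the Cauchy--Schwarz inequality, this changes the annealed expectations, and w.o.p.\ the quenched ones, by negligible amounts.

After division by $W$, $W^2$ and $W\La^2\sqrt t$ respectively, each of the three truncated functions is a signed sum of at most four functions $f(z,y)=f_1(z)g(y)$. Here $0\le g\le1$, $|f_1|\le1$, and $f_1$ is non-decreasing with Lipschitz constant $C/W$. It is thus enough to show that for such $f$ and every $A'$, w.o.p.,
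\begin{equation}\label{eq:conc}
|E_{0,\om}[f(X_T)]-E[f(X_T)]|\le\La^{-A'} .
\end{equation}

Let $\tau=t^{\beta/2}$. The laws of $T$ and $T+\tau$ are at total variation distance at most $\tau/t$, and $|Z_\tau|\le3\tau$ up to a negligible probability. Define $F_\pm$ by (\ref{eq:F}), with $O=\Z^{d-1}$, $\alpha=q_\tau$ and $z_0=\pm\lceil3\tau\rceil$. By monotonicity,
\[
F_--C\tau/t\le E_{0,\om}[f(X_T)]\le F_++C\tau/t,\qquad\mE[F_+]-\mE[F_-]\le C\tau/W\le Ct^{-\beta/2}.
\]
We bound the Green function $G$ that appears in Proposition \ref{prop:V} i). The times $s\le\sqrt\tau$ contribute at most $C/\sqrt\tau$, since $q_{\tau+s}\le C/\tau$. For the later times and $|x|\le t^2$, we use the translates of Proposition \ref{prop:green}, with $(\sqrt\tau,t)$ in place of $(t,t')$. For $|x|>t^2$, $G(x)$ is negligible. Hence $V\le\exp(-c\sqrt\La)$ outside an event of probability at most $\exp(-\La^{1+c'})$, for some $c'\in(0,1)$. In every environment, $V\le C\La$.

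Now apply (\ref{eq:BBLM}) with $k=\La^{1+c'/2}$. It shows that $\|F_\pm-\mE[F_\pm]\|_k$ is smaller than any power of $1/\La$. Markov's inequality with exponent $k$ then gives (\ref{eq:conc}), outside an event of probability at most $2e^{-k}$.
\end{proof}

For $1\le K\le\La$, an exponential time with mean $Kt$ is the sum of $N$ independent copies of $T$, where $N$ is an independent geometric variable with mean $K$. We apply Proposition \ref{prop:moments} at the start of each of these steps. The events that $N>\La^3$, that the walk leaves the ball of radius $t^2$, or that the environment is exceptional, make negligible contributions. Two different axial increments have a product with expectation $\mathfrak m(t)^2+O(\La^{-A}Q(t))$. Since $A$ is arbitrary and $E[N^2]\le2K^2$, we obtain, for every $A$,
\begin{equation}\label{eq:rec}
\begin{aligned}
\mathfrak m(Kt)&=K\mathfrak m(t)+O\big(\La^{-A}\sqrt{Q(t)}\,\big),\\
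Q(Kt)&=KQ(t)+O\big(K^2\mathfrak m(t)^2+\La^{-A}Q(t)\big).
\end{aligned}
\end{equation}
Put $r(t)=\mathfrak m(t)^2/Q(t)$. We distinguish two cases. In both we use sequences $t_{k+1}=t_k\log t_k$. If $t_0$ is large, then $\log t_k\ge k$, and hence $\sum_k(\log t_k)^{-2}<\infty$.

\subsection{The ballistic case}

Suppose that $r(t)\ge\La^{-200}$ for arbitrarily large $t$. For such $t$, (\ref{eq:rec}) with $K=\La$ gives
\[
r(t\La)\ge c\min(\La r(t),1)\ge(\log(t\La))^{-200}.
\]
So the inequality persists along a sequence $(t_k)$ as above. By (\ref{eq:rec}) again, for $t\in[t_k,t_{k+1}]$,
\[
\frac{\mathfrak m(t)}t=\frac{\mathfrak m(t_k)}{t_k}\,\big(1+O((\log t_k)^{-2})\big).
\]
Therefore $\mathfrak m(t)/t$ converges to a non-zero limit. Say that it is positive.

Let $\ell\cdot e_1\ge1/2$, $b>0$, and $t=L^{1/10}$. Observe the walk at the partial sums of independent copies of $T$, during $\lfloor L\rfloor$ steps. Up to a negligible probability, it moves by at most $Ct\La^2$ within each step. We have $Q(t)\le Ct^2$, and $Y$ is centered. By Proposition \ref{prop:moments}, w.o.p.\ the increments of $X\cdot\ell$ have conditional means at least $ct$. We apply Azuma's inequality to the truncated increments. Up to a negligible probability, $X\cdot\ell$ stays above $-bL$ during these steps, and exceeds $L$ at the last one.

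Thus $P[X_{T_{\ell,b,L}}\cdot\ell<0]$ decays faster than any power of $L$. By Theorem \ref{thm:poly}, condition $(T)|e_1$ holds and the limiting velocity is non-zero. This velocity is parallel to $e_1$, because $Y_s/s\to0$. This is alternative i).

\subsection{The diffusive case}

Suppose now that $r(t)<\La^{-200}$ for all large $t$. This is the case when $\om^+(0)$ and $\om^-(0)$ have the same law, since then $\mathfrak m=0$. By (\ref{eq:rec}), for $1\le K\le\La$,
\[
\frac{Q(Kt)}{Kt}=\frac{Q(t)}t\,\big(1+O(\La^{-199})\big).
\]
As before, it follows that $Q(t)/t\to D\in(0,\infty)$. Consequently $\sigma(t)\le C\sqrt t$ and $|\mathfrak m(t)|\le C\La^{-100}\sqrt t$.

Let $n$ be a power of $2$, and $t=n/(\log n)^{40}$. Observe the walk at the partial sums of independent copies of $T$, during $O(n/t)$ steps. By the Borel--Cantelli lemma, for $\mP$-a.e.\ $\om$, the conclusion of Proposition \ref{prop:moments} and the quenched form of Proposition \ref{prop:scale} ii) hold for all large such $n$ and all $|x|\le t^2$. The walk stays in this ball with $P_{0,\om}$-probability tending to one, and there:
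\begin{itemize}
\item the conditional means of the increments add up to $O(\La^{-100}n/\sqrt t)=o(\sqrt n)$;
\item each conditional covariance matrix equals $t\,(\mathrm{diag}(D,2\gamma,\dots,2\gamma)+o(1))$;
\item up to a negligible probability, the walk moves by at most $C\La^{16}\sqrt t=o(\sqrt n)$ within each step. In particular, Lindeberg's condition holds.
\end{itemize}
The $k$-th observation time is $kt+o(n)$ in probability, uniformly for $k=O(n/t)$. The functional central limit theorem for martingales, see \cite{EK}, Chapter 7, gives the convergence in ii) along powers of $2$. Convergence along all $n$ follows by Brownian scaling.

The two alternatives clearly exclude each other. This finishes the proof of Theorem \ref{thm:main}, and of Corollary \ref{cor:kalikow}. \hfill$\Box$

\section{Appendix}

\subsection{Estimates for the transverse walk}

The following bounds are standard consequences of the local central limit theorem and of exponential martingales, see \cite{LL}. Let $d'=d-1\ge2$. For $s\ge1$ and $r\ge1$,
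\begin{equation}\label{eq:srw1}
\begin{gathered}
q_s(y)\le Cs^{-d'/2},\qquad\|q_s(\cdot+y)-q_s\|_1\le C|y|/\sqrt s,\\
P[\,\sup_{u\le s}|Y_u|\ge r\sqrt s]\le C\exp\big(-c\min(r^2,r\sqrt s)\big).
\end{gathered}
\end{equation}
Let $T$ be exponential with mean $t$, and let $\mu$ be the law of $Y_T$. For each $R>1$ and large $t$,
\begin{equation}\label{eq:srw2}
t^{d'/2}\mu(y)\ge c(R)\ \text{ if }|y|\le R\sqrt t,\qquad t^{d'/2}\mu(y)\le C(R)\ \text{ if }|y|\ge\sqrt t/R .
\end{equation}
Moreover, $\limsup_t\mu[\,|y|\notin[\sqrt t/R,R\sqrt t]\,]\to0$ as $R\to\infty$.

When $d'=2$, let $g_0=\int_0^\infty e^{-s/t}q_s\,ds$. For $1\le r^2\le\tau\le t/2$,
\begin{equation}\label{eq:srw3}
\begin{gathered}
g_0(0)\ge c\log t,\qquad\sup(q_\tau*g_0)\le C\log(t/\tau),\\
P_{q_\tau}[\,|Y_s|\le r\text{ for some }s\le T]\le C\,\frac{\log(t/\tau)}{\log(t/r^2)} .
\end{gathered}
\end{equation}
For the last bound, consider the expected time spent before $T$ in the disc of radius $2r$. It is at most $Cr^2\log(t/\tau)$ when the walk starts from $q_\tau$. It is at least $cr^2\log(t/r^2)$ when the walk starts in the disc of radius $r$.

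\subsection{Two quoted results}

Let $F$ be a bounded function of independent variables, and let $V$ be the sum, over the variables, of the squared largest change of $F$ when that variable alone is modified. Theorem 2 of Boucheron, Bousquet, Lugosi and Massart \cite{BBLM} gives, with a universal constant $C$,
\begin{equation}\label{eq:BBLM}
\|F-\mE[F]\|_k\le C\sqrt k\,\|\sqrt V\|_k,\qquad k\ge2 .
\end{equation}
For countably many variables, one conditions on all but finitely many of them and passes to the limit. In particular, if $V\le v$ everywhere, then $\mP[\,|F-\mE[F]|\ge u]\le C\exp(-cu^2/v)$.

The second result combines Berger, Drewitz and Ram\'irez \cite{BDR}, Guerra and Ram\'irez \cite{GR}, and Sznitman \cite{szn01}.

\begin{thm}\label{thm:poly}
Consider a nearest neighbor walk in a uniformly elliptic i.i.d.\ environment on $\Z^d$, $d\ge2$. Suppose that $P[X_{T_{\ell',b,L}}\cdot\ell'<0]$ decays faster than any power of $L$, for all $b>0$ and all $\ell'$ in a neighborhood of $\ell$. Then $(T)|\ell$ holds, and $X_n/n$ converges $P$-a.s.\ to a deterministic vector whose scalar product with $\ell$ is positive.
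\end{thm}

\end{document}
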